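\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\vol}{\operatorname{vol}}

\title{Almost all prime knots are asymmetric satellites}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of prime knots with at most $n$ crossings is $\mu^{n+O(\sqrt n\log n)}$ for a constant $\mu$, and that all but an exponentially small proportion of them contain linearly many disjoint copies of any given locally unknotted tangle. It follows that hyperbolic knots are exponentially rare among prime knots. Moreover, the proportion of prime knots that are invertible, amphichiral or periodic tends to zero. In particular, almost no prime knot is the double branched cover of a knotoid.
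\end{abstract}

\maketitle

\section{Introduction}

Barbensi, Buck, Harrington and Lackenby \cite{BBHL} showed that the double branched cover $\gamma_S$ identifies knotoids, up to reversion and rotation, with strongly invertible knots. Their sharpest results hold when the knot is hyperbolic. It is natural to ask how many knots satisfy either condition. The tables suggest that symmetry slowly becomes unusual, whereas hyperbolicity is the rule: only $32$ of the $1.7$ million prime knots with at most $16$ crossings are not hyperbolic \cite{HTW}.

Little has been proved about large crossing numbers. Let $\PP_n$ be the set of prime knots with at most $n$ crossings, and let $p_n=|\PP_n|$. It was conjectured that the proportion of hyperbolic knots in $\PP_n$ tends to $1$ (see \cite{Adams}). Malyutin \cite{Malyutin} showed that this is incompatible with the additivity of the crossing number. Belousov and Malyutin \cite{BM} then disproved it, by showing that the proportion of satellites has positive upper limit. This still allows the overwhelming majority of prime knots to be hyperbolic. As for $p_n$, it lies between two exponentials \cite{ES,Welsh}, but to our knowledge $p_n^{1/n}$ was not known to converge.

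Our main result is a pattern theorem for prime knots. We say that a knot $K$ \emph{contains} a tangle $T$ if some ball meets $K$ in a copy of $T$.

\begin{thm}\label{thm:pattern}
Let $T$ be a locally unknotted tangle without closed components. There is $\delta>0$ such that, for all large $n$, all but at most $e^{-\delta n}p_n$ knots in $\PP_n$ contain at least $\delta n$ disjoint copies of $T$.
\end{thm}

This settles the question of the genericity of hyperbolic knots.

\begin{cor}\label{cor:sat}
There is $\delta>0$ such that, for all large $n$, the proportion of knots in $\PP_n$ that are not satellites is at most $e^{-\delta n}$. In particular, the proportion of hyperbolic knots tends to zero exponentially fast.
\end{cor}

It also shows that the double branched cover and the Jones and HOMFLY polynomials, being invariant under mutation, almost never determine a prime knot.

\begin{cor}\label{cor:mut}
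There is $\delta>0$ such that, for all large $n$, all but at most $e^{-\delta n}p_n$ knots in $\PP_n$ are related by mutations to at least $e^{\delta n}$ distinct knots.
\end{cor}

Symmetry cannot be excluded by the presence of a tangle, and it requires a further argument. Call $K$ \emph{symmetric} if some diffeomorphism of $(S^3,K)$ reverses the orientation of $S^3$, reverses the orientation of $K$, or is non-trivial of finite order.

\begin{thm}\label{thm:sym}
For every $\varepsilon>0$ and all large $n$, the proportion of symmetric knots in $\PP_n$ is at most $\exp(-n^{1-\varepsilon})$. Thus almost all prime knots are chiral and non-invertible, and have no cyclic or free period.
\end{thm}

Since lifts of knotoids are strongly invertible, we obtain the following.

\begin{cor}
The proportion of knots in $\PP_n$ lying in the image of $\gamma_S$ tends to zero.
\end{cor}

All of these results depend on a precise estimate for $p_n$.

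\begin{thm}\label{thm:growth}
The limit $\mu=\lim p_n^{1/n}$ exists. There is a constant $C$ such that, for all $n\geq3$,
$$\mu^n e^{-C\sqrt n\log n}\leq p_n\leq n^C\mu^n.$$
\end{thm}

Pattern theorems go back to Kesten's work on self-avoiding walks \cite{Kesten}, and Theorem \ref{thm:growth} is an analogue of the Hammersley--Welsh bound \cite{HW}. Results of this kind are known for knot \emph{diagrams} \cite{Chapman1}, and for \emph{alternating} links and knots \cite{SunT,Thistlethwaite,Chapman2}, where the flyping theorem tells us when two diagrams are equivalent. We follow Kesten in counting the ways to insert a pattern. As in \cite{Malyutin,BM}, we use the uniqueness of torus decompositions to undo an insertion.

The difficulty is that almost nothing is known about the minimal diagram of a general knot. In particular, insertions at different places might all give the same knot. We show that the number of inequivalent places is controlled from below by hyperbolic volume, adapting an argument of Cooper \cite{Cooper}. We then show that few knots in $\PP_n$ have small volume. This needs a polynomial bound on Dehn filling and gluing coefficients, which we obtain from an estimate in the spirit of Gromov's bound on the Hopf invariant \cite{GromovBook}.

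\subsection*{Structure of the paper}
In Section \ref{sec:prelim} we use a hyperbolic knotoid to build tangles that can be recognised inside a knot. Section \ref{sec:closure} explains how to close up part of a diagram without forgetting it. In Section \ref{sec:sites} we show that most minimal diagrams offer many inequivalent places for an insertion. Theorem \ref{thm:growth} is proved in Section \ref{sec:growth}, Theorem \ref{thm:pattern} and its corollaries in Section \ref{sec:pattern}, and Theorem \ref{thm:sym} in Section \ref{sec:sym}.

Knots are oriented and taken up to isotopy. Identifying reverses and mirror images changes every count by a factor of at most $4$. We use the following notation:
\begin{itemize}
\item $c(K)$ is the crossing number of $K$, and $\Sigma(K)$ is its double branched cover;
\item $\|Y\|$ is the simplicial volume of a $3$-manifold $Y$;
\item $\omega(n)=\sqrt n\log n$ and $\mu=\limsup p_n^{1/n}$;
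\item $C$ is a positive constant that may change from line to line. It is universal, except that it may depend on a tangle that has been fixed.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

There are at most $C^n$ knots with at most $n$ crossings \cite{Welsh}, and $\mu\geq2$ by \cite{ES}.

Simplicial volume is additive under cutting along spheres and incompressible tori, and it does not increase under Dehn filling. For a hyperbolic manifold it is proportional to the volume, and hence is at least a constant times the number of cusps \cite{Soma,Thurston}. The exterior of $K$ and $\Sigma(K)$ have triangulations with at most $Cc(K)$ tetrahedra, so their simplicial volumes are at most $Cc(K)$.

\subsection{Tangles and double branched covers}
A \emph{tangle} is a ball together with at least two disjoint properly embedded arcs. A ball meeting a knot or tangle in a single unknotted arc is called \emph{trivial}. A tangle is \emph{locally unknotted} if every sphere meeting it in two points bounds a trivial ball.

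Let $X(T)$ denote the double branched cover of a $2$-string tangle $T$. We call $T$ \emph{prime} if $X(T)$ is irreducible with incompressible boundary. Equivalently, $T$ is locally unknotted and no disc separates its strings. A knot that is the union of two prime tangles is prime \cite{Lickorish}, and $\Sigma(K)$ is irreducible when $K$ is prime.

A prime tangle is \emph{shielded} if the JSJ piece of $X(T)$ containing $\partial X(T)$ is hyperbolic. A ball $B$ meeting a knot $K$ in two arcs is \emph{essential} if $\partial X(B)$ is incompressible in $\Sigma(K)$. Isotopies of such balls are isotopies of the pair $(S^3,K)$. We write $\Ss(K)$ for the set of homeomorphism types of the essential shielded balls of $K$, disregarding all orientations.

\begin{lemma}\label{lem:char}
Let $K$ be prime. There is a family of disjoint \emph{characteristic spheres}, unique up to isotopy, such that any family of disjoint essential shielded balls can be isotoped to be bounded by copies of characteristic spheres. There are at most $C\|\Sigma(K)\|$ isotopy classes of essential shielded balls.

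Moreover, $|\Ss(R)|\leq C\|\Sigma(R)\|$ for every knot $R$.
\end{lemma}

\begin{proof}
Take the Conway spheres in the characteristic splitting of the orbifold $(S^3,K)$ with cone angle $\pi$ \cite{BS}. An incompressible Conway sphere adjacent to a hyperbolic piece belongs to this splitting. Each essential shielded ball is determined by a cusp of a hyperbolic piece of $\Sigma(K)$, which gives the bound.

If $B$ is an essential shielded ball of $R$, removing the local knots from its complement leaves a prime tangle. So $B$ is also an essential shielded ball of a prime summand of $R$.
\end{proof}

\subsection{Markers}
The knot $8_{20}$ is hyperbolic, and its symmetry group is generated by a strong inversion (see \cite{KS} and \cite[Section 6]{BBHL}). Let $G$ be the quotient of its exterior. In the language of \cite{BBHL}, this is the tangle formed by the edges $e_\pm$ in the complement of a knotoid lifting to $8_{20}$. It is shielded. By Mostow rigidity, every self-homeomorphism of $G$ preserves orientation, and is isotopic to the identity on the four-punctured boundary sphere.

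Let $W$ be the exterior of the Whitehead link. Its quotient by a strong inversion is $S^2\times I$ with four arcs. Given a prime tangle $T$, glue it into one boundary sphere without creating a closed component. The result is a shielded tangle $\sh(T)$, with $X(\sh(T))=W\cup X(T)$.

Now let $\tau=\sh(T)$, and form a tangle sum $G+\tau$ without closed components. Then $X(G+\tau)$ consists of $X(G)$ and $X(\tau)$ attached to $(\text{pair of pants})\times S^1$. We define the \emph{marker}
$$M(\tau)=\sh(G+\tau),$$
choosing the gluing so that the $S^1$-fibre is not the longitude of the adjacent component of the Whitehead link. We draw $M(\tau)$ in a square, with one string joining the two upper corners and the other joining the two lower ones. All these gluings can be taken from a fixed finite list, so the diagram of $M(\tau)$ has at most $C$ more crossings than that of $T$.

\begin{lemma}\label{lem:marker}
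Let $M=M(\tau)$ be a marker.
\begin{enumerate}
\item In any knot containing $M$, the balls $G$ and $\tau$ inside $M$ are essential.
\item Every self-homeomorphism of $M$ preserves orientation, and is isotopic to the identity on the four-punctured boundary sphere.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear if $M$ is essential. Otherwise the double branched cover of the knot has a Dehn filling of $X(M)$ as a connected summand. The only filling of one cusp of $W$ with compressible boundary is the meridional one (see \cite{MP}). It gives a solid torus whose meridian is not the $S^1$-fibre. Its union with $(\text{pair of pants})\times S^1$ is Seifert fibred over an annulus, and so has incompressible boundary. In every case $\partial X(G)$ and $\partial X(\tau)$ remain incompressible.

For (2), we may assume that the homeomorphism preserves the characteristic splitting of $M$. As $G$ and $\tau$ are not homeomorphic, it preserves $G$. So it preserves orientation, and fixes the endpoints of some string of $M$. Its lift acts on $H_1(\partial X(M))$ with finite order, since $W$ is hyperbolic, and preserves the rational longitude. Hence it preserves every slope. A mapping class of the four-punctured sphere that preserves all slopes and fixes a puncture is trivial.
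\end{proof}

To \emph{erase} a marker in a knot is to replace it by two horizontal arcs. This is well defined by (2), and the result is a knot. We write $\nu_M(K)$ for the maximal number of disjoint copies of $M$ in $K$. By (1),
\begin{equation}\label{eq:vol}
\|\Sigma(K)\|\geq\nu_M(K)\,\|X(G)\|.
\end{equation}

\begin{lemma}\label{lem:disjoint}
Let $\MM$ be a set of markers such that the numbers $\|X(M)\|$ lie in an interval $(V-\|W\|,V]$. Let $K$ be prime, with $\|\Sigma(K)\|>2V$. Then every ball of $K$ homeomorphic to a member of $\MM$ is essential. Given a disjoint family of such balls, any other such ball is either isotopic to one of them or can be isotoped off all of them.
\end{lemma}

\begin{proof}
If a copy of $M$ is not essential, then $\Sigma(K)$ has a filling of $X(M)$ as a summand. This summand is non-trivial by Lemma \ref{lem:marker}, so it is all of $\Sigma(K)$, and $\|\Sigma(K)\|\leq V$. Hence all the balls are essential, and we may take them to be bounded by characteristic spheres. Two distinct ones are disjoint, are nested, or cover $S^3$. Nested ones would have volumes differing by at least $\|W\|$. If they covered $S^3$, we would have $\|\Sigma(K)\|\leq2V$.
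\end{proof}

\section{Closures of tangles}\label{sec:closure}

Consider a knot $K$ and some disjoint balls, called \emph{holes}, whose boundaries each meet $K$ in at least four points. The part of $(S^3,K)$ outside the holes is a \emph{fragment}. The boundary of each hole is identified with a standard sphere having its marked points on the equator. Fragments are considered up to orientation-preserving homeomorphisms that respect these identifications. A fragment is \emph{clean} if every sphere in it meeting $K$ twice bounds a trivial ball inside the fragment.

Diagrams give rise to fragments. Disjoint circles in the projection sphere can be made round, and they then span disjoint spheres orthogonal to it. Each complementary region of the circles determines a fragment.

Let $P$ be a fragment. On the equatorial disc of a hole with $b$ marked points, draw two concentric circles, and $b$ radial arcs that start at the marked points and cross both circles. Join the inner ends of the arcs in adjacent pairs. The $2b$ intersection points and the edges between them form the \emph{web} of the hole. It contains the prism graph, which is $3$-connected.

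Doing this in every hole turns $P$ into a connected $4$-valent graph in $S^3$. Let $P^+$ be the result of removing a small ball around each vertex. We recover $P$ from $P^+$ by removing a thin neighbourhood of a spanning tree of each prism, and forgetting the other web edges.

A \emph{closure} of $P$ is a knot obtained by filling the vertex balls with shielded tangles. The graph has an Euler circuit, so there is a closure using only copies of $G$, each inserted in one of three fixed ways. We call it a \emph{standard closure}. If $P$ has a diagram with $n$ crossings and $b$ marked points in total, a standard closure has a diagram with at most $n+Cb$ crossings.

\begin{lemma}\label{lem:prime}
Any closure of a clean fragment is prime, and its vertex balls are essential.
\end{lemma}

\begin{proof}
We first show that $P^+$ is clean. Let $F\subset P^+$ be a sphere meeting the graph twice. It cannot separate the vertices of a web. So if $F$ meets a web edge, it meets it twice, and one side of $F$ contains only a subarc of that edge. This subarc is unknotted, since it lies on an unknotted cycle. If $F$ misses the webs, it lies in $P$ and bounds a trivial ball there. This ball contains no vertex, and hence no web edge.

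A disc compressing a vertex sphere in $P^+$ would cut the complement of that vertex ball into two balls, each with two points on its boundary. By cleanness neither could contain a vertex, which is absurd. Thus the vertex spheres are incompressible, and they are essential by the equivariant loop theorem. An innermost disc argument moves any sphere meeting the closure twice off the vertex spheres. It then lies in $P^+$ or in a prime tangle, and bounds a trivial ball.
\end{proof}

The framing argument in the next proof is the one used for $\theta$-curves in \cite{KSWZ}.

\begin{lemma}\label{lem:recover}
The fragment $P$ is determined by $P^+$, together with the labelling of the vertex balls by the vertices of the webs.
\end{lemma}

\begin{proof}
Suppose that $P_1^+\cong P_2^+$, and place the webs of both in the same position. We obtain an orientation-preserving homeomorphism $h$ of $S^3$ taking one graph to the other, equal to the identity on the vertex balls. After an isotopy, $h$ fixes each web edge $e$ and gives $t_e$ full twists to its neighbourhood.

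The planar framing of a cycle in a web is the zero framing, so it is preserved by $h$. Hence the $t_e$ sum to zero along every cycle. The ends of a prism edge $e$ are joined by two further internally disjoint paths, and the three cycles so formed give $t_e=0$. Therefore we may take $h$ to be the identity near a spanning tree of each prism, and $P_1\cong P_2$.
\end{proof}

\begin{cor}\label{cor:recover}
Fix the number of marked points on each hole, with total $b$. A knot in $\PP_n$ is a standard closure of at most $(Cn)^{2b}$ clean fragments.
\end{cor}

\begin{proof}
By Lemmas \ref{lem:char} and \ref{lem:prime}, there are at most $Cn$ choices for each of the $2b$ vertex balls. There are three choices for the identification of its boundary. These determine $P^+$.
\end{proof}

\begin{lemma}\label{lem:face}
An essential shielded ball $B$ of a closure that is disjoint from the vertex balls is disjoint from the webs. Hence it lies in $P$.
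\end{lemma}

\begin{proof}
Suppose that $B$ meets an edge of a web, and let $f$ be a face of the web adjacent to that edge. As $\partial B$ is incompressible, we can modify $f$ so that $f\cap\partial B$ contains no circles. A component of $f\cap B$ is then a disc containing one or both strings of $B$ in its boundary. Its preimage in $X(B)$ is a disc or an annulus, with essential boundary.

A disc is impossible. An annulus must be boundary-parallel, since $B$ is shielded. But the covering involution exchanges its two sides, so $X(B)$ would be a solid torus.
\end{proof}

\section{Sites and hyperbolic volume}\label{sec:sites}

\subsection{Sites}
Fix a minimal diagram of each prime knot $K$. Let $E$ be the exterior of $K$, and let $\tE$ be its universal cover. The regions of the diagram, joined along the vertical arcs at the crossings, form a $2$-complex cutting $E$ into two $3$-cells \cite{Menasco}. Each region is an ideal polygon, whose ideal vertices are the edges of the diagram around it.

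Divide every region with more than two sides into ideal triangles. In each triangle draw a tripod running to its three edges of the diagram, with different tripods disjoint. A thin disc around a tripod spans a ball meeting $K$ in three arcs without crossings. We call this ball a \emph{site}.

A lift of the triangle determines a triple of components of $\partial\tE$. The site is \emph{essential} if these are distinct. Let $A$ be the group of homeomorphisms of $(S^3,K)$ preserving both orientations. Two essential sites are \emph{equivalent} if a lift of an element of $A$ takes one triple to the other. Let $s(K)$ be the number of equivalence classes.

\begin{lemma}\label{lem:siteclean}
The complement of any non-empty set of essential sites is a clean fragment.
\end{lemma}

\begin{proof}
As $K$ is prime, a sphere meeting it twice bounds a trivial ball $B$. Each lift of $B\cap E$ meets just one component of $\partial\tE$, so $B$ contains no essential site.
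\end{proof}

The rest of this section is devoted to the following result.

\begin{prop}\label{prop:sites}
Every prime knot has $s(K)\geq1$. For $t\geq1$, at most $n^{Ct}$ knots in $\PP_n$ have $s(K)\leq t$.
\end{prop}

\subsection{Straightening}
Each JSJ piece of $E$ is hyperbolic, a torus knot exterior, a cable space or a composing space (see \cite{Budney}). In the last three cases the base orbifold is hyperbolic.

Let $H$ be a piece, pushed into the interior of $E$. Let $\tH$ be a lift, with stabiliser $\Gamma$. Let $Z$ be $\HH^3$ together with the cusp points of $H$ or, in the Seifert case, $\HH^2$ together with the cusp points of the base. With the horoball topology, $Z$ is contractible. Every point of $\tE\setminus\tH$ lies behind one component of $\partial\tH$, and so determines a cusp point. This extends to a $\Gamma$-equivariant map $\kappa\colon\tE\to Z$, which on the interior of $\tH$ is a homeomorphism onto $\HH^3$ or the Seifert projection onto $\HH^2$.

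\begin{rmk}\label{rmk:degree}
Let $\kappa'$ be an equivariant map that agrees with $\kappa$ on $\partial\tE$ and outside a $\Gamma$-cocompact set. Since $\Gamma$ acts freely on $\tE$ and $Z$ is contractible, the two maps are equivariantly homotopic through such maps. So in the hyperbolic case $\kappa'$ has degree one. In the Seifert case, the preimage in $\tE/\Gamma$ of a generic point of the base is homologous to a regular fibre.
\end{rmk}

The lifts of the pieces form a tree, with the components of $\partial\tE$ as leaves. Three distinct leaves determine three distinct cusp points for exactly one lift of one piece, their median. We call this piece the \emph{centre} of the corresponding site. Let $s_H$ be the number of classes of essential sites with centre in the $A$-orbit of $H$. Then $s(K)=\sum s_H$, where the sum has one term for each orbit of pieces.

If $H$ is hyperbolic, let $F_H$ be the finite group of isometries of $H$ induced by its stabiliser in $A$.

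\begin{lemma}\label{lem:centre}
For every piece $s_H\geq1$. If $H$ is hyperbolic, then $\vol(H/F_H)\leq\pi s_H$.
\end{lemma}

\begin{proof}
Define $\kappa'$ by sending each lifted triangle to the straight, possibly degenerate, ideal triangle on its three cusp points, and each bigon to a geodesic or a point. Extend equivariantly over the $3$-cells, using a constant map whenever possible. Remark \ref{rmk:degree} applies.

Suppose that $H$ is Seifert fibred and $s_H=0$. Then all the straight triangles are degenerate, so the preimage of a generic point lies inside the $3$-cells and is null-homologous. But a regular fibre has infinite order in $H_1(\tE/\Gamma)=H_1(H)$, a contradiction.

Suppose that $H$ is hyperbolic, and write $H/F_H=\HH^3/\Gamma'$. Let $U$ be the union of all $\Gamma'$-translates of the non-degenerate straight triangles. They fall into at most $s_H$ orbits, so $U/\Gamma'$ has area at most $\pi s_H$.

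Let $\Omega$ be a component of $\HH^3\setminus U$. Since $\kappa'$ has degree one, the image of the boundary of some $3$-cell has non-zero winding number about $\Omega$. So $\Omega$ lies in the convex hull of finitely many cusp points, and has finite volume. The isoperimetric inequality in $\HH^3$ gives $2\vol(\Omega)\leq\operatorname{area}(\partial\Omega)$. Sum this over the $\Gamma'$-orbits of components, dividing each term by the order of the stabiliser. Each triangle is counted from both sides, and we obtain $\vol(H/F_H)\leq\pi s_H$.
\end{proof}

\subsection{Linking numbers}
A bound on volume leaves the Dehn filling and gluing coefficients free. For a general manifold with $n$ tetrahedra they can be exponentially large, which would be too weak for us. The next lemma rules this out for knots in $\PP_n$.

\begin{lemma}\label{lem:link}
Let $K\in\PP_n$, and let $H$ be a hyperbolic piece of its exterior. Let $\alpha$ and $\beta$ be closed $2$-forms with compact support in the interior of $H$, of pointwise norm at most $1$ in the complete hyperbolic metric. If $d\eta=\alpha$ on $S^3$, then
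$$\Bigl|\int_{S^3}\beta\wedge\eta\Bigr|\leq n^C.$$
\end{lemma}

\begin{proof}
Identify $H$ with the hyperbolic manifold truncated beyond the supports. Extend $\eta$ over the cusps by pulling back under a smooth map that collapses them to $\partial H$ and is the identity near the supports. Using this map, we regard geodesics ending at cusp points as paths in $\tH$ ending on $\partial\tH$.

Call a point of $\tE$ \emph{outer} if it lies in no lift of $H$. The components of the set of outer points are simply connected, and $\eta$ is closed on them. For outer points $v$ and $w$, choose a path from $v$ to $w$ that enters only the lifts of $H$ separating them, and crosses each along the geodesic between the two relevant cusp points. The integral $I(v,w)$ of $\eta$ along this path does not depend on the choice.

For a point $x$ in the copy of $\HH^3$ belonging to a lift $\tH$, define $\psi_v(x)$ in the same way, ending with the geodesic ray to $x$ from the cusp point of $v$. Nearby rays from a cusp point, with endpoints at distance $d$, enclose area at most $d$. Hence
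\begin{equation}\label{eq:cone}
|\eta-d\psi_v|\leq1.
\end{equation}
A triangle of these paths bounds a disc which meets each lift of $H$ in a straight triangle, and at most one of those is non-degenerate. Hence
\begin{equation}\label{eq:tri}
|I(u,v)+I(v,w)+I(w,u)|\leq\pi,\qquad|I(v,w)+\psi_w-\psi_v|\leq\pi.
\end{equation}

Realise $K$ as a lattice knot in one face of the boundary of a $4$-cube of side $Cn$. Subdividing gives a triangulation of $S^3$ with at most $n^C$ tetrahedra in which $E$ is a subcomplex. In it, every simple edge loop bounds a singular disc made of at most $n^C$ triangles. Order the vertices. Equivariantly assign an outer point to each vertex of $\tE$, leaving the vertices on $\partial\tE$ where they are.

Then $I$ is a simplicial $1$-cochain on $E$. Extend it over the neighbourhood of $K$ by integrating $\eta$ along the edges. Its coboundary is bounded by $\pi$, by \eqref{eq:tri}. Add to each $\psi_v$ a constant depending only on the image of $v$ in $E$. This changes $I$ by a coboundary and preserves \eqref{eq:cone} and \eqref{eq:tri}. We may thus assume that $I$ vanishes on a spanning tree of the triangulation of $S^3$. Then $|I|\leq n^C$ on all edges.

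For a simplex $\sigma$ of $\tE$, let $\int_\sigma$ denote the sum, over all lifts $\tH$, of the integrals over the straight ideal simplex determined by the vertices of $\sigma$. For a triangle or tetrahedron, at most one term is non-zero. By Remark \ref{rmk:degree}, $\int\beta\wedge\eta$ is the signed sum of $\int_\sigma\beta\wedge\eta$ over one lift of each tetrahedron of $E$.

Put $m[u,v,w]=\int_{[u,v,w]}\psi_u\beta$. For $\sigma=[v_0,v_1,v_2,v_3]$, Stokes' theorem gives
$$\int_\sigma\beta\wedge\eta=\int_\sigma\beta\wedge(\eta-d\psi_{v_0})+\int_{[v_1,v_2,v_3]}(\psi_{v_0}-\psi_{v_1})\beta+m(\partial\sigma).$$
The cochain $m$ descends to $E$ and vanishes on $\partial E$, so the last terms cancel in the sum. The first term is at most $2$ in absolute value, by \eqref{eq:cone} and the bound on the volume of an ideal tetrahedron. The second is at most $\pi(\pi+n^C)$, by \eqref{eq:tri}.
\end{proof}

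\subsection{Knots with few sites}
We need the theorem of J\o rgensen and Thurston in the following form (see \cite[Section 5.11]{Thurston} and \cite{KR}, and \cite{DM} for orbifolds).

\begin{lemma}\label{lem:thick}
Every orientable hyperbolic $3$-orbifold $O$ of finite volume contains disjoint cusp neighbourhoods and tubes of radius at least $2$, each with boundary of area at least $1/C$, with the following property. Their complement is compact, and has a triangulation with at most $C\vol(O)$ tetrahedra, with edges of length at most $C$, and with the singular set as a subcomplex.
\end{lemma}

\begin{proof}
The points displaced by less than a Margulis constant, by an element whose order is infinite or at least $7$, form disjoint cusps and tubes. Shrink each by distance $1$, and keep only the cusps and the tubes of radius at least $2$. Their complement has uniformly bounded geometry: the local groups have bounded order, balls of a fixed small radius have definite volume, and the boundary has bounded curvature, definite area and a collar of definite width. So a net at a fixed small scale has at most $C\vol(O)$ points, and its Voronoi cells can be compatibly divided into boundedly many tetrahedra each.
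\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sites}]
The first claim follows from Lemma \ref{lem:centre}. Suppose that $s(K)\leq t$. We may assume that $t\leq Cn$. There are at most $t$ orbits of pieces.

For a piece $H$, let $X_H$ be the union of $H$ and everything that $H$ separates from $K$. It is the exterior of a knot $J_H$, which is $K$ or a companion of $K$. By \cite{Lackenby}, $c(J_H)\leq10^{13}n$. Choose one piece in each orbit and orient its knot. We describe these knots one at a time, working towards $K$.

If $H$ is Seifert fibred, then $J_H$ is a torus knot, a cable of an earlier knot, or a connected sum of earlier knots and their reverses. The cabling parameters and the multiplicities are at most $Cn$, because the genus of $J_H$ is. Each orbit lies directly below only one orbit. So there are at most $n^{Ct}$ possibilities for all of these data together.

Let $H$ be hyperbolic, and put $F=F_H$. Apply Lemma \ref{lem:thick} to $H/F$, and let $H_0\subset H$ be the preimage of the triangulated part. The group $F$ has order at most $C\vol(H)\leq Cn$. It acts faithfully on the Euclidean torus $\partial X_H$, with linear parts $\pm1$, so it has one of at most $n^C$ isomorphism types. The triangulated manifold $H_0$, with its action of $F$, is determined by the triangulation of $H_0/F$ and an element of $F$ for each face. By Lemma \ref{lem:centre}, there are at most $n^{Cs_H}$ possibilities.

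Choose one torus $Q\subset\partial H_0$ from each $F$-orbit. There are at most $Cs_H$ of them. Since $H_0$ has at most $Cn$ tetrahedra, we can read off from the triangulation a basis of $H_1(Q)$ consisting of loops of length at most $Cn$. Let $Q\times[0,1]$ be the collar of width $1$ in the adjacent tube or cusp.

A basis curve is Poincar\'e dual to $d\rho\wedge\vartheta$. Here $\rho$ is a cut-off function of the collar coordinate, and $\vartheta$ is a harmonic form on $Q$ whose norm is at most the length of the curve divided by the area of $Q$. We may support this form in either half of the collar, and its norm is at most $Cn$. By Lemma \ref{lem:link}, the entries of the Seifert matrix of $Q\subset S^3$ in this basis are at most $n^C$. This matrix determines the two slopes that are null-homologous on the two sides of $Q$. So there are at most $n^C$ possibilities for these slopes and their orientations.

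If $Q$ bounds a tube, the slopes tell us how to fill it. If $Q=\partial X_H$, they give the oriented meridian of $J_H$. Otherwise they tell us how to attach the exterior of an earlier knot, which we name in one of at most $t$ ways. Each element of $F$ extends to a homeomorphism of $X_H$, so this determines what is attached to all the other tori. Hence there are at most $n^{Cs_H}$ possibilities for $J_H$, given the earlier knots. Multiplying over the orbits completes the proof.
\end{proof}

\section{The growth of prime knots}\label{sec:growth}

\subsection{Joining knots}

\begin{lemma}\label{lem:tangles}
To each prime knot $K$ we can associate a prime tangle $T_K$ with at most $c(K)+C$ crossings, in such a way that at most $n^C$ knots in $\PP_n$ give homeomorphic tangles $\sh(T_K)$.
\end{lemma}

\begin{proof}
Take a standard closure of the complement of one essential site, and let $T_K$ be the complement of one vertex ball. It is prime by Lemmas \ref{lem:siteclean} and \ref{lem:prime}. Since $W$ is a JSJ piece with finite isometry group, $\sh(T_K)$ determines $T_K$ and the identification of its boundary up to boundedly many choices. So it determines the closure up to boundedly many choices, and Corollary \ref{cor:recover} applies.
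\end{proof}

\begin{lemma}\label{lem:join}
There is an integer $c_0$ such that $p_ap_b\leq(a+b)^Cp_{a+b+c_0}$ for all $a,b\geq3$.
\end{lemma}

\begin{proof}
Given $K\in\PP_a$ and $K'\in\PP_b$, glue $\sh(T_K)$ to $\sh(T_{K'})$ so as to form a knot. It is prime, and both tangles are essential shielded balls in it. The claim follows from Lemmas \ref{lem:char} and \ref{lem:tangles}.
\end{proof}

\subsection{Splitting knots}

\begin{lemma}\label{lem:split}
There is $\theta\in(0,1/4)$ such that the following holds for large $N$. To all but at most $2^{N/2}$ of the prime knots $K$ with $c(K)=N$, we can associate integers $n_1,\dots,n_k$ and knots $K_i\in\PP_{n_i}$ such that:
\begin{enumerate}
\item $2\leq k\leq1/\theta$, each $n_i\geq\theta N$, and $N\leq\sum n_i\leq N+C\sqrt N$;
\item at most $e^{C\omega(N)}$ knots $K$ give the same $(K_1,\dots,K_k)$;
\item for any fixed marker $M$, we have $\nu_M(K)\geq\sum\nu_M(K_i)-C\sqrt N$.
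\end{enumerate}
\end{lemma}

\begin{proof}
A minimal diagram of $K$ is a $2$-connected $4$-valent plane graph, so it has a bond carving decomposition of width at most $C\sqrt N$ (see \cite{SeyT} and \cite{dMPSS}). That is, there are disjoint circles, each meeting the diagram at most $C\sqrt N$ times, which cut the sphere into discs containing one crossing and pairs of pants containing none. The dual tree is trivalent. So some subfamily of the circles cuts the sphere into regions that each contain between $\theta N$ and $4\theta N$ crossings. We may assume that each circle meets the diagram at least four times. The corresponding spheres cut $(S^3,K)$ into at most $1/\theta$ fragments.

Suppose that a fragment is not clean. Since $K$ is prime, the fragment contains a sphere bounding a trivial ball $B$ of $K$, such that $B$ contains at least one of its holes. Delete all the cutting spheres inside $B$, so that the fragment absorbs those holes. Repeat until all the fragments are clean or no cutting sphere remains.

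Suppose that no sphere remains. Then some original fragment $P$ has absorbed all of its holes. Start with a standard closure of $P$, and follow these absorptions in order. Each one replaces the contents of a ball meeting the knot in one arc by an unknotted arc, and so passes to a connected summand. The final result is $K$. Thus $K$ is a prime summand of a knot with at most $4\theta N+C\sqrt N$ crossings. Such a knot has at most $N$ summands. If $\theta$ is small enough, there are at most $2^{N/2}$ possibilities for $K$.

Otherwise we have $k\geq2$ clean fragments. Let $K_i$ be their standard closures, and let $n_i$ be the numbers of crossings in the resulting diagrams. The $K_i$ are prime by Lemma \ref{lem:prime}, and (1) holds. There are at most $N^C$ ways to choose the numbers of marked points and the pairing of the holes, so (2) follows from Corollary \ref{cor:recover}.

For (3), if $\|\Sigma(K_i)\|\leq2\|X(M)\|$, then $\nu_M(K_i)\leq C$ by \eqref{eq:vol}. Otherwise, by Lemmas \ref{lem:char} and \ref{lem:disjoint}, we may take $\nu_M(K_i)$ disjoint copies of $M$, and also the vertex balls, to be bounded by characteristic spheres. There is no characteristic sphere inside $G$. So each copy either contains a vertex ball or is disjoint from them all. At most $C\sqrt N$ copies are of the first kind. The others lie in $K$, by Lemma \ref{lem:face}.
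\end{proof}

It follows that a modest saving at one scale gives an exponential saving at all larger scales. Let $\nu$ be either the zero function or $\nu_M$ for a fixed marker $M$, and put
$$a_n=\sum_{K\in\PP_n}e^{-\nu(K)}.$$

\begin{prop}\label{prop:scale}
There are constants $D$ and $r_0$ with the following property. If for some $r\geq r_0$ we have $a_n<\mu^ne^{-D\omega(n)}$ for all $n\in[\theta r,r]$, then $\limsup a_n^{1/n}<\mu$.
\end{prop}

\begin{proof}
The hypothesis consists of finitely many strict inequalities. So we can choose $\lambda\in[1.9,\mu)$ such that $a_n\leq f(n):=\lambda^ne^{-D\omega(n)}$ on $[\theta r,r]$. We prove by induction that $a_N\leq f(N)$ for all $N>r$. Lemma \ref{lem:split} gives
$$a_N\leq a_{N-1}+2^{N/2}+e^{C\omega(N)}\max\prod_ia_{n_i},$$
where the maximum is over the tuples satisfying (1). For large $N$, every such $n_i$ lies in $[\theta r,N-1]$. Moreover $\sum\sqrt{n_i}\geq(\sqrt\theta+\sqrt{1-\theta})\sqrt N$, so $\sum\omega(n_i)\geq(1+\gamma)\omega(N)$ for a fixed $\gamma>0$.

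The third term is therefore at most $e^{(C-\gamma D)\omega(N)}f(N)$, with $C$ independent of $D$ and $\lambda$. Choose $D$ so that this is at most $0.2f(N)$. Then, if $r_0$ is large, the first term is at most $0.6f(N)$ and the second is at most $0.2f(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Put $N_j=2^j(n+c_0)-c_0$. Applying Lemma \ref{lem:join} repeatedly with $a=b$ gives
$$\log p_{N_j}\geq2^j(\log p_n-C\log n),$$
with $C$ independent of $j$. Letting $j\to\infty$, we get $(n+c_0)\log\mu\geq\log p_n-C\log n$. This is the upper bound.

Let $d(n)=n\log\mu-\log p_n$. By Proposition \ref{prop:scale} with $\nu=0$, for every large $n$ there is $a\in[\theta n/2,n/2]$ with $d(a)\leq D\omega(a)$. Lemma \ref{lem:join} then gives
$$d(n)\leq d(n-a-c_0)+C\omega(n).$$
As $n-a-c_0\leq(1-\theta/2)n$, iterating gives $d(n)\leq C\omega(n)$. This is the lower bound, and the existence of the limit follows.
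\end{proof}

\section{Tangles in generic knots}\label{sec:pattern}

\subsection{Inserting markers}
For each prime knot $K$, fix one site from each equivalence class. Let $S$ be a set of $m\geq1$ of these sites. Each has six marked points, so its web has $12$ vertices.

The vertices can be smoothed so that the web becomes the original three arcs of the site. To see this, colour the regions of the disc black and white, so that the original arcs cut off the three black regions meeting the boundary. Take a spanning forest of the black graph with one of those regions in each component, and smooth so as to join black regions exactly along the forest. Fix such a smoothing.

Now assign a marker to each of the $12m$ vertices. Insert it in a fixed position, chosen so that erasing it gives the smoothing. We obtain a knot $K'$, from which $K$ is recovered by erasing the inserted markers. By Lemmas \ref{lem:siteclean} and \ref{lem:prime}, $K'$ is prime and the inserted markers are essential. If each marker has at most $\ell$ crossings, then $c(K')\leq c(K)+12m\ell$.

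\begin{lemma}\label{lem:undo}
Given $K'$ and the family of inserted balls, there are at most $C^m$ possibilities for $K$, $S$ and the assignment of markers. Here $C$ is universal.
\end{lemma}

\begin{proof}
Specify which of the $12$ vertices of a web each ball occupies. Lemma \ref{lem:marker}(2) then determines the identification of its boundary, and following the edges sorts the balls into webs. By Lemma \ref{lem:recover}, we recover the complement of the sites. Refilling the sites gives $K$, together with the sites up to an element of $A$. Our chosen sites are pairwise inequivalent, so this determines $S$ and the assignment.
\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{thm:marker}
For every marker $M$ there is $\delta>0$ such that, for large $n$, at most $e^{-\delta n}p_n$ knots in $\PP_n$ have $\nu_M(K)<\delta n$.
\end{thm}

\begin{proof}
Put $m=\lceil n^{2/3}\rceil$ and $t=\lceil n^{9/10}\rceil$. Let $\mathcal{A}$ be the set of knots in $\PP_n$ with $\nu_M(K)<m$ and $s(K)\geq t$. For each $K\in\mathcal{A}$ and each set $S$ of $m$ chosen sites, insert $M$ at every vertex. This gives a knot $K'\in\PP_{n+Cm}$.

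Lemma \ref{lem:disjoint} applies to $K'$, since $\|\Sigma(K')\|\geq12\|X(M)\|$. So the copies of $M$ in $K'$ form, up to isotopy, a disjoint family that includes the inserted ones. The others lie in $K$, so the family has at most $13m$ members. Thus there are at most $2^{13m}$ candidates for the inserted balls. By Lemma \ref{lem:undo} and Theorem \ref{thm:growth},
$$|\mathcal{A}|\binom tm\leq C^mp_{n+Cm}\leq C^m\mu^n.$$
Hence $|\mathcal{A}|\leq(Cm/t)^m\mu^n\leq e^{-m}\mu^n$ for large $n$.

Now take $\nu=\nu_M$ in the definition of $a_n$. Counting separately the knots with $s(K)<t$, those in $\mathcal{A}$, and those with $\nu_M(K)\geq m$, we obtain from Proposition \ref{prop:sites} that
$$a_n\leq n^{Ct}+e^{-m}\mu^n+e^{-m}p_n<\mu^ne^{-D\omega(n)}$$
for all large $n$. By Proposition \ref{prop:scale}, there is $\lambda<\mu$ with $a_n\leq\lambda^n$ for large $n$. So at most $e^{\delta n}\lambda^n$ knots in $\PP_n$ have $\nu_M(K)<\delta n$. For small $\delta$ this is at most $e^{-\delta n}p_n$, by Theorem \ref{thm:growth}.
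\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pattern}]
The tangle $T$ is a clean fragment with one hole. The complement of a vertex ball in a standard closure is a prime tangle $T'$ containing $T$. Apply Theorem \ref{thm:marker} to $M(\sh(T'))$.
\end{proof}

\subsection{Satellites and mutants}

\begin{proof}[Proof of Corollary \ref{cor:sat}]
Let $T$ consist of two parallel strings, tied together in a trefoil. Its exterior contains a trefoil exterior $Y$. The manifold $X(T)$ consists of two copies of $Y$ attached to $(\text{pair of pants})\times S^1$, so $T$ is prime.

Suppose that $K$ contains $M(\sh(T))$. By Lemma \ref{lem:marker}(1), the torus $\partial Y$ lifts to incompressible tori in $\Sigma(K)$. So it is incompressible and not boundary-parallel in the exterior of $K$, and $K$ is a satellite. Now apply Theorem \ref{thm:marker}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mut}]
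Fix a marker $M$, and suppose that $\nu=\nu_M(K)$ is large. By \eqref{eq:vol} and Lemma \ref{lem:disjoint}, a family of $\nu$ disjoint copies of $M$ contains every copy up to isotopy. Reglue each by an element of the Klein four-group of mutations. In each of the $4^\nu$ resulting knots the family still contains every copy, since a further one could be made disjoint from it and would then lie in $K$.

An equivalence between two of these knots therefore restricts to a self-homeomorphism of the complement of the balls. By Lemma \ref{lem:marker}(2), its boundary maps lie in the Klein four-group, and they determine one regluing from the other. This group acts freely on the four endpoints, and the underlying graph is connected. So all the boundary maps are determined by the image of one endpoint. Hence we obtain at least $4^\nu/4\nu$ distinct knots, and Theorem \ref{thm:marker} completes the proof.
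\end{proof}

\section{Amphichirality, invertibility and periodicity}\label{sec:sym}

In a symmetric knot every marker has a partner.

\begin{lemma}\label{lem:partner}
Let $K$ be a prime knot, with a symmetry $f$ as in the definition of a symmetric knot. If $B$ is an essential marker in $K$, then $f(B)$ is not isotopic to $B$.
\end{lemma}

\begin{proof}
Suppose that it is. By Lemma \ref{lem:marker}(2), $f$ preserves the orientations of $S^3$ and of $K$, so $f$ has finite order. The characteristic spheres can be chosen to be $f$-invariant, by the equivariant torus decomposition of $\Sigma(K)$ \cite{MS}. Then $f(B)=B$, and $f$ fixes the four points of $K\cap\partial B$. So $f$ fixes $K$ pointwise, contradicting the solution of the Smith conjecture.
\end{proof}

The idea is now to insert markers of types that do not occur in $K$, and to recognise them as the markers without partners. However, the insertion may destroy the partner of a marker that was already present. We deal with this by erasing all the markers, which makes the destroyed partners reappear.

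\begin{proof}[Proof of Theorem \ref{thm:sym}]
We may assume that $\varepsilon<1/2$. Put
$$m=\lceil n^{1-\varepsilon}\rceil,\qquad t=\lceil n^{1-\varepsilon/2}\rceil,\qquad\ell=\lceil3\log_\mu n\rceil.$$
Note that $\omega(\ell)=o(\log n)$. By Lemma \ref{lem:tangles} and Theorem \ref{thm:growth}, there is a set $\MM$ of at least $\mu^\ell n^{-o(1)}\geq n^{3-o(1)}$ markers $M(\tau)$, each with at most $\ell+C$ crossings, such that the tangles $\tau$ are pairwise non-homeomorphic. Their simplicial volumes are at most $C\ell$. At the cost of a factor $C\ell$, we may assume that these lie in an interval $(V-\|W\|,V]$ with $V\leq C\ell$.

Let $\mathcal{A}$ be the set of symmetric knots in $\PP_n$ with $s(K)\geq t$ and $\|\Sigma(K)\|>2V$. The knots failing one of the last two conditions form an exponentially small proportion of $\PP_n$, by Proposition \ref{prop:sites}, Theorem \ref{thm:marker} and \eqref{eq:vol}.

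Take $K\in\mathcal{A}$ and a set $S$ of $m$ chosen sites, with complement $P$. Fix a maximal disjoint family $\mathcal{O}$ of copies of members of $\MM$ in $P^+$. These \emph{old} markers are also markers of $K$. Let $R$ be the knot obtained from $K$ by erasing them. Then $\|\Sigma(R)\|\leq\|\Sigma(K)\|\leq Cn$, so $|\Ss(K)\cup\Ss(R)|\leq Cn$ by Lemma \ref{lem:char}. Assign to the $12m$ vertices distinct markers $M(\tau)\in\MM$ with
$$\tau\notin\Ss(K)\cup\Ss(R).$$
For large $n$ there are at least $(|\MM|/2)^{12m}$ such assignments. Let $K'$ be the resulting knot.

We claim that $K'$ determines the inserted balls. By Lemma \ref{lem:disjoint} and the maximality of $\mathcal{O}$, the old and the inserted markers are, up to isotopy, all the copies of members of $\MM$ in $K'$. Erasing all of them gives $R$, so $K'$ determines $R$. Call one of them \emph{single} if no other has the same type $M(\tau)$, and if $\tau\notin\Ss(R)$.

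Every inserted marker is single, since an old marker of the same type would give $\tau\in\Ss(K)$. Now let $B$ be an old marker, of type $M(\tau)$, and let $f$ be a symmetry of $K$. By Lemmas \ref{lem:disjoint} and \ref{lem:partner}, applied in $K$, one of the following holds:
\begin{itemize}
\item $f(B)$ is isotopic to a different old marker, which then has the same type as $B$;
\item $f(B)$ can be isotoped off all the old markers. It then survives in $R$, and $\tau\in\Ss(R)$ by Lemma \ref{lem:marker}(1).
\end{itemize}
In either case $B$ is not single. So the inserted markers are exactly the single ones, which proves the claim.

By Lemma \ref{lem:undo} and Theorem \ref{thm:growth},
$$|\mathcal{A}|\binom tm\Bigl(\frac{|\MM|}{2}\Bigr)^{12m}\leq C^mp_{n+12m(\ell+C)}\leq C^m\mu^{n+12m\ell}.$$
As $|\MM|\geq\mu^\ell n^{-o(1)}$, this gives $|\mathcal{A}|\leq\mu^nn^{-(\varepsilon/2-o(1))m}$. Since $p_n\geq\mu^ne^{-C\omega(n)}$ and $\omega(n)=o(m)$, we conclude that $|\mathcal{A}|\leq e^{-2m}p_n$ for large $n$. The theorem follows.
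\end{proof}

Our bound for symmetric knots falls just short of being exponential. Also, our results concern knots ordered by their own crossing number. They do not describe a typical knotoid, since the edges $e_\pm$ of its $\theta$-curve may add many crossings to a knotoid diagram.

\begin{ques}
Are symmetric knots exponentially rare among prime knots? Does the proportion of hyperbolic knotoids, among prime knotoids with at most $n$ crossings, tend to zero?
\end{ques}

\end{document}
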